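\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=20mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\op}{\mathrm{op}}

\begin{document}
\title[Polynomial-time Gaussian coupling]{Polynomial-time Gaussian coupling with optimal error in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60F05, 60F17, 49Q22, 68W20}
\keywords{Multivariate central limit theorem, strong approximation, algorithmic optimal transport, stochastic localization, forward and backward martingales}

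\begin{abstract}
Let $S$ be a sum of $n$ independent centered random vectors in $\R^d$ of norm at most $B$. We give two polynomial-time algorithms. The first turns the summands into a vector $G$ that is exactly Gaussian with the covariance of $S$. The second turns $G$ into exactly independent summands with the prescribed laws. They sample the two conditional laws of one coupling, under which $S-G$ has $L^p$ norm at most $CBp$ in every direction, with $C$ absolute. This order is optimal for every $p\geqslant2$. The algorithms use only the bound $B$, the covariance matrix and independent draws of the summands.

Thus the optimal Wasserstein rate for bounded summands, and its coordinate-wise refinement, are attained by a coupling that can be sampled efficiently. As applications we round a Gaussian vector to independent signs while preserving given linear statistics, and we obtain polynomial-time Hungarian constructions with polylogarithmic error for vector random walks and for multivariate empirical distribution functions on a grid.
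\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

For independent centered random vectors $X_1,\ldots,X_n$ in $\R^d$ with $|X_i|\leqslant B$, put $S=\sum_iX_i$ and $\Sigma=\Cov(S)$. The Wasserstein form of the central limit theorem asks how close $S$ can be brought to $G\sim N(0,\Sigma)$ on a common probability space. On the line, the quantile coupling gives $\E(S-G)^2\leqslant CB^2$ \cite{rio-w}, and quantile couplings of blocks are the basis of the Hungarian construction \cite{kmt}. In several dimensions the classical tools are Yurinskii's coupling \cite{yur,cmu}, whose error bound grows like a power of $n$, and the multivariate Hungarian construction \cite{zai}, whose bound contains a large power of $d$. For i.i.d.\ summands the correct Euclidean error was found up to a logarithm in \cite{zhai,emz}, and \cite{bonis} removed the logarithm for isotropic laws.

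For arbitrary covariance, \cite[Corollary~2.1]{fang} recently gave a coupling with
\begin{equation}\label{eq:fang}
\E|S-G|^2\leqslant16B^2d .
\end{equation}
Ruan \cite[Theorem~1.1]{ruan} then proved the coordinate-wise conjecture of \cite{fang}. For bounded summands and an eigenbasis $(\theta_j)$ of $\Sigma$, his theorem gives one coupling with
\begin{equation}\label{eq:ruan}
\E\ip{\theta_j}{S-G}^2\leqslant CB^2,\qquad j=1,\ldots,d .
\end{equation}

These results show that a good coupling exists, but they give no efficient way to draw from it. The couplings of \cite{emz,fang,ruan} follow the posterior mean of $S$ given a noisy observation of $S$. For a sum of $n$ randomly signed vectors, that mean is a ratio of two sums with $2^n$ terms. Computing an optimal transport cost from a product measure is \#P-hard \cite{tskn}, and the general algorithm of \cite{bemn} requires that the target can be sampled one coordinate at a time, given the earlier coordinates. This leaves a basic question. Can the Gaussian vector of the central limit theorem be computed from the data, and the data from the Gaussian vector, without loss in the error?

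Theorem~\ref{thm:main} answers both parts affirmatively, with a bound that holds in all directions and for all moments. To our knowledge, no polynomial-time coupling was previously known to attain even the order of \eqref{eq:fang}.

The construction treats one random sign at a time. The signs treated so far are stored in an exactly Gaussian array. The next sign is added to this array as a weak signal, and scalar quantile transforms make the array Gaussian again. Every posterior mean that occurs is a hyperbolic tangent. The difficulty is that the errors of the steps are dependent and must cancel. We write their leading part as a sum of forward and backward martingales, and we bring the remainder into the same form by mixing in a small, state-dependent amount of fresh noise. Random halving then reduces general summands to signs.

Several ingredients have a history. The matrices $D_R(t)$ and the process $A_k$ below are adapted from \cite[Proposition~3.1]{ruan}, which rests on stochastic localization \cite{eldan,em}. Replacing one summand at a time against a Gaussian background appears in \cite{zhai}. Successive conditional quantile transforms go back to \cite{rosen} and are the basis of posterior matching \cite{sf}, and a Gaussian invariant state is used for vector balancing in \cite{lss}. The use of forward and backward martingales is the idea of Lyons and Zheng \cite{lz}. Random ordering is used for a related purpose in \cite{oz}, and repeated halving is familiar from discrepancy theory, see \cite{dm}.

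\subsection{notations}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_{\op}$ for the operator norm, $\|\cdot\|_p$ for the $L^p$ norm, and $\preccurlyeq$ for the order of symmetric matrices. The letters $C,c$ denote positive absolute constants. A \emph{sign} is uniform on $\{-1,1\}$. For a sequence $(z_k)$, put $\Delta z_k=z_k-z_{k-1}$ and $z_{\leqslant k}=(z_1,\ldots,z_k)$. With $\Phi$ the standard normal distribution function, let
\[
F_{m,\beta}(y)=\frac{1+m}{2}\Phi(y-\beta)+\frac{1-m}{2}\Phi(y+\beta),\qquad |m|<1,\ \beta\geqslant0 .
\]

Running time is counted in the real-number model. An \emph{operation} is an arithmetic operation, a comparison, an evaluation of $\sqrt{\cdot}$, $\exp$, $F_{m,\beta}$ or $F_{m,\beta}^{-1}$, a draw of a standard normal variable, or a draw of an independent copy of one of the $X_i$.

We use two moment inequalities, both for $p\geqslant2$. Martingale differences $Z_j$ satisfy \cite[Theorem~2.1]{rio-m}
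\begin{equation}\label{eq:M1}
\Big\|\sum_jZ_j\Big\|_p^2\leqslant(p-1)\sum_j\|Z_j\|_p^2 .
\end{equation}
If the $g_j$ are adapted standard normal variables, each independent of the past, and the $\alpha_j$ are predictable, then
\begin{equation}\label{eq:M2}
\Big\|\sum_j\alpha_jg_j\Big\|_p^2\leqslant(p-1)\sum_j\|\alpha_j\|_p^2 .
\end{equation}
Indeed, hypercontractivity \cite{nelson} gives $\E|x+\alpha g|^p\leqslant(x^2+(p-1)\alpha^2)^{p/2}$ for constants $x,\alpha$. Apply this conditionally, use the triangle inequality in $L^{p/2}$, and iterate.

\subsection{main result}

\begin{theorem}\label{thm:main}
Let $X_1,\ldots,X_n$ be independent centered random vectors in $\R^d$ with $|X_i|\leqslant B$ almost surely. Let $S=\sum_iX_i$ and $\Sigma=\Cov(S)$. There is a coupling of $(X_1,\ldots,X_n)$ with $G\sim N(0,\Sigma)$ that has the following properties.

(i) For every unit vector $\theta$ and every $p\geqslant2$,
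\begin{equation}\label{eq:main}
\|\ip{\theta}{S-G}\|_p\leqslant CBp .
\end{equation}

(ii) Given $(X_1,\ldots,X_n)$, an exact sample from the conditional law of $G$ can be drawn with $O(n^8d^3)$ operations.

(iii) Given $G$, an exact sample from the conditional law of $(X_1,\ldots,X_n)$ can be drawn with $O(n^8d^3)$ operations.

Both algorithms receive $B$ and $\Sigma$. Their only other access to the laws of the $X_i$ is through at most $2n^2$ independent draws.
\end{theorem}

\begin{remark}
The case $p=2$ gives $\Cov(S-G)\preccurlyeq CB^2I_d$, which contains \eqref{eq:fang} and \eqref{eq:ruan} up to constants. Markov's inequality with $p=2+x$ gives
\begin{equation}\label{eq:tail}
\P\big(|\ip{\theta}{S-G}|>CB(1+x)\big)\leqslant e^{-x},\qquad x\geqslant0 .
\end{equation}
The papers \cite{fang,ruan} also treat unbounded summands, which we do not. We have not optimized the exponent $8$, and we do not analyze rounding errors.
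\end{remark}

\section{The case of random signs}

Fix an integer $K$, and put $h=1/K$ and $t_k=kh$. For a positive semi-definite matrix $R$ and $t\geqslant0$, let
\[
J_R(t)=(I_d+tR)^{-1},\qquad D_R(t)=RJ_R(t).
\]
Then $\|J_R(t)\|_{\op}\leqslant1$ and $\|D_R(t)\|_{\op}\leqslant\min\{\|R\|_{\op},1/t\}$. The resolvent identity gives
\begin{gather}
J_R(t)-J_R(t+h)=hD_R(t+h)J_R(t),\qquad D_R(t)-D_R(t+h)=hD_R(t)D_R(t+h),\label{eq:res-t}\\
D_{R'}(t)-D_R(t)=t^{-1}\big(J_R(t)-J_{R'}(t)\big)=J_{R'}(t)(R'-R)J_R(t).\label{eq:res-R}
\end{gather}
A \emph{Gaussian array} is a family $\xi=(\xi_1,\ldots,\xi_K)$ of independent $N(0,I_d)$ vectors. For $1\leqslant q\leqslant K$ define
\[
W_q(R,\xi)=\sqrt h\sum_{k=1}^qD_R(t_k)\xi_k .
\]
This Gaussian vector has covariance close to $R$.

\begin{lemma}\label{lem:cov}
We have $0\preccurlyeq R-\Cov W_q(R,\xi)\preccurlyeq(t_q^{-1}+h\|R\|_{\op}^2)I_d$.
\end{lemma}

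\begin{proof}
For an eigenvalue $\lambda$ of $R$, the function $D(t)=\lambda/(1+t\lambda)$ is nonincreasing and $\int_t^\infty D^2=D(t)$. Hence $D(h)-D(t_q+h)\leqslant h\sum_{k\leqslant q}D(t_k)^2\leqslant\lambda$. Finally $\lambda-D(h)\leqslant h\lambda^2$ and $D(t_q+h)\leqslant1/t_q$.
\end{proof}

The main estimate couples independent signs with a Gaussian array.

\begin{theorem}\label{thm:signs}
Let $N\geqslant2$, $K\geqslant N^3$, and let $a_1,\ldots,a_N\in\R^d$ have norm at most one. Put $R=\sum_ia_ia_i^\top$. There is a coupling of independent signs $\eps_1,\ldots,\eps_N$ with a Gaussian array $\xi$ such that, for every unit vector $\theta$, every $p\in[2,N]$ and $q=\lfloor K/p\rfloor$,
\begin{equation}\label{eq:signs}
\Big\|\Big\langle\theta,\sum_i\eps_ia_i-W_q(R,\xi)\Big\rangle\Big\|_p\leqslant Cp .
\end{equation}
The coupling depends measurably on $(a_i)$. Each of its two conditional laws can be sampled with $O(NKd^3)$ operations.
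\end{theorem}

The index $q$ enters only the analysis, and the coupling does not depend on it. We always have
\begin{equation}\label{eq:tq}
1/(2p)\leqslant t_q\leqslant1/p .
\end{equation}
The proof occupies Sections~\ref{sec:step}--\ref{sec:sum}.

\section{Gaussian observation of one sign}\label{sec:step}

In this section and the next, $R$ is any positive semi-definite matrix, $|a|\leqslant1$, and $R'=R+aa^\top$. We assume $\|R'\|_{\op}\leqslant N$ and $K\geqslant N^3$. Define
\[
b_k=J_R(t_k)a,\qquad \beta_k=\sqrt h\,|b_k|,\qquad e_k=b_k/|b_k|,\qquad \tau_k=\sum_{j=1}^k\beta_j^2\leqslant t_k .
\]
If $a=0$, let $e_k$ be a fixed unit vector. The step below then leaves the array unchanged.

The inputs of the step are a Gaussian array $\xi$, a sign $\eps$ and a standard normal vector $g=(g_1,\ldots,g_K)$, all independent. Start from $u_0=m_0=0$. For $k=1,\ldots,K$, first add the sign to the array:
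\begin{equation}\label{eq:observe}
x_k=\ip{e_k}{\xi_k},\qquad y_k=x_k+\beta_k\eps,\qquad u_k=u_{k-1}+\beta_ky_k,\qquad m_k=\tanh u_k .
\end{equation}
Next apply a quantile transform:
\begin{equation}\label{eq:quantile}
\eta_k=\Phi^{-1}\big(F_{m_{k-1},\beta_k}(y_k)\big).
\end{equation}
Then mix in fresh noise. With
\[
w_k=u_{k-1}^2+t_k,\qquad \bar w_k=\min\{1,w_k\},\qquad s_k=\sqrt{t_k}\,|b_k|\,\bar w_k,\qquad \rho_k=(1-s_k^2)^{1/2},
\]
put
\begin{equation}\label{eq:rotate}
\zeta_k=\rho_k\eta_k+s_kg_k,\qquad g_k^*=s_k\eta_k-\rho_kg_k .
\end{equation}
The output is
\begin{equation}\label{eq:output}
\xi'_k=\xi_k+(\zeta_k-x_k)e_k .
\end{equation}
The step is causal in $k$: every variable with index $k$ is a function of $\xi_{\leqslant k}$, $\eps$ and $g_{\leqslant k}$. Write $\Y_k=\sigma(y_{\leqslant k})$.

\begin{proposition}\label{prop:step}
(i) We have $m_k=\E[\eps\mid\Y_k]$, and $\eta_k$ is standard normal and independent of $\Y_{k-1}$.

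(ii) The output $\xi'$ is a Gaussian array, and $g^*$ is a standard normal vector independent of $\xi'$.

(iii) The vector $y_{\leqslant k}$ is a function of $(\xi'_{\leqslant k},g^*_{\leqslant k})$. The conditional law of $(\eps,x_{\leqslant k})$ given $(\xi'_{\leqslant k},g^*_{\leqslant k})$ equals its conditional law given $\Y_k$.

(iv) The step takes $O(Kd^3)$ operations. So does sampling the conditional law of $(\xi,\eps)$ given $\xi'$.
\end{proposition}

\begin{proof}
\textbf{1}. The likelihood ratio of $\eps=1$ to $\eps=-1$, given $y_{\leqslant k}$, is $e^{2u_k}$. Thus $\E[\eps\mid\Y_k]=\tanh u_k$, and the conditional distribution function of $y_k$ given $\Y_{k-1}$ is $F_{m_{k-1},\beta_k}$. This function is continuous and strictly increasing, which proves (i).

\textbf{2}. Given $(y_{\leqslant k-1},g_{\leqslant k-1})$, the pair $(\eta_k,g_k)$ is standard normal in $\R^2$, and \eqref{eq:rotate} is a fixed orthogonal map. Hence the pairs $(\zeta_k,g_k^*)$ are independent and standard normal. The components $\xi_k^\perp=\xi_k-x_ke_k$ are independent of $(\eps,x,g)$, and $\xi'_k=\xi_k^\perp+\zeta_ke_k$. This proves (ii).

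\textbf{3}. The map \eqref{eq:rotate} is its own inverse. Starting from $\zeta_k=\ip{e_k}{\xi'_k}$ and $g_k^*$, we can therefore compute, successively in $k$,
\begin{equation}\label{eq:inverse}
\eta_k=\rho_k\zeta_k+s_kg_k^*,\qquad g_k=s_k\zeta_k-\rho_kg_k^*,\qquad y_k=F_{m_{k-1},\beta_k}^{-1}(\Phi(\eta_k)).
\end{equation}
Here $s_k,\rho_k,m_{k-1}$ are known from the earlier $y_j$. Consequently $(\xi'_{\leqslant k},g^*_{\leqslant k})$ and $(y_{\leqslant k},g_{\leqslant k},\xi^\perp_{\leqslant k})$ generate the same sigma-field. Since $(g,\xi^\perp)$ is independent of $(\eps,x)$, we obtain (iii).

\textbf{4}. Each $b_k$ is found by solving a linear system, and the rest of the step costs $O(d)$ operations for each $k$. To reverse the step, draw a standard normal $g^*$, run \eqref{eq:inverse}, draw $\eps\in\{-1,1\}$ with mean $m_K$, and put $\xi_k=\xi'_k+(y_k-\beta_k\eps-\zeta_k)e_k$. By (ii) and (iii), this samples the required law.
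\end{proof}

The quantile transform essentially subtracts the predicted signal.

\begin{lemma}\label{lem:mu}
We have $\eta_k=y_k-\beta_k\mu_k$, where $|\mu_k|\leqslant1$ and $\|\mu_k-m_{k-1}\|_p\leqslant C\sqrt{hp}$ for all $p\geqslant2$.
\end{lemma}

\begin{proof}
We may assume $\beta_k>0$. For $0\leqslant s\leqslant\beta_k$, define $z(s)$ by $F_{m_{k-1},s}(z(s))=\Phi(\eta_k)$. Then $z(0)=\eta_k$ and $z(\beta_k)=y_k$. Implicit differentiation gives $z'(s)=\tanh(u_{k-1}+sz(s))$. Let $\mu_k$ be the average of $z'$ over $[0,\beta_k]$. Since $|z'|\leqslant1$, we have $|z(s)|\leqslant|y_k|+\beta_k$, and so $|\mu_k-m_{k-1}|\leqslant\beta_k(|y_k|+\beta_k)$. Now use $\beta_k\leqslant\sqrt h$ and $\|y_k\|_p\leqslant C\sqrt p$.
\end{proof}

\section{Expansion of one step}\label{sec:expand}

Let $v_k=\sum_{j\leqslant k}\beta_jx_j=u_k-\tau_k\eps$. This variable has law $N(0,\tau_k)$ and is independent of $\eps$. Put $\varphi_k=\eps(v_k^2-\tau_k)$ and
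\begin{align*}
A_k&=\E[\eps-v_k\mid\Y_k]=(1+\tau_k)m_k-u_k,\\
M_k&=\E[\varphi_k\mid\Y_k]=(u_k^2+\tau_k^2-\tau_k)m_k-2\tau_ku_k .
\end{align*}
Both $\eps-v_k$ and $\varphi_k$ are martingales for the filtration $\sigma(\eps,x_{\leqslant k})$, which contains $\Y_k$. Hence $A_k$ and $M_k$ are $(\Y_k)$-martingales starting from zero. Gaussian moment bounds give
\begin{equation}\label{eq:moments}
\|\varphi_k\|_p+\|M_k\|_p+\|w_k\|_p\leqslant Cpt_k,\qquad p\geqslant2 .
\end{equation}

The error of the step will be expressed through $A_k$. The next lemma shows that $A_k$ agrees with $-M_k/3$ to leading order.

\begin{lemma}\label{lem:cancel}
We have
\[
\Delta A_k+\tfrac13\Delta M_k=\psi_k\beta_k\eta_k+\delta_k,
\]
where $\psi_k$ is $\Y_{k-1}$-measurable with $|\psi_k|\leqslant2w_k\bar w_k$, and the $\delta_k$ are $(\Y_k)$-martingale differences with $\|\delta_k\|_p\leqslant Chp$ for all $p\geqslant2$.
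\end{lemma}

\begin{proof}
\textbf{1}. Write $A_k+M_k/3=r(\tau_k,u_k)$, where
\[
r(\tau,u)=\Big(1+\frac{2\tau+\tau^2+u^2}{3}\Big)\tanh u-\Big(1+\frac{2\tau}3\Big)u,\qquad 0\leqslant\tau\leqslant1 .
\]
With $z=\tanh u$, direct differentiation yields
\[
\partial_ur=\tfrac13(u-z)(u+3z)-\tfrac13u^2z^2-\tfrac23\tau z^2+\tfrac13\tau^2(1-z^2).
\]
The bounds $|u-z|\leqslant|u|^3/3$ and $|z|\leqslant|u|$ give $|\partial_ur|\leqslant(u^2+\tau)^2$. The bounds $|u-z|\leqslant|u|$ and $|z|\leqslant\min\{1,|u|\}$ give $|\partial_ur|\leqslant2(u^2+\tau)$. Since $\tau_{k-1}\leqslant t_k$, the variable $\psi_k=\partial_ur(\tau_{k-1},u_{k-1})$ satisfies the stated bound.

\textbf{2}. Define $\delta_k$ by the stated identity. It is a martingale difference by Proposition~\ref{prop:step}(i). The derivatives of $\tanh$ decay exponentially, so
\[
|\partial_u^2r|\leqslant C,\qquad |\partial_ur|+|\partial_\tau r|\leqslant C(1+|u|).
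\]
We have $\Delta\tau_k\leqslant h$, $\Delta u_k=\beta_ky_k$, and $|\beta_ky_k-\beta_k\eta_k|\leqslant h$ by Lemma~\ref{lem:mu}. Taylor's formula gives $|\delta_k|\leqslant Ch(1+y_k^2+|u_{k-1}|+|u_k|)$, and the moment bound follows.
\end{proof}

We need three more deterministic quantities,
\[
c_k=J_{R'}(t_k)a,\qquad f_k=D_{R'}(t_k)c_k,\qquad \nu_k=t_k\ip{a}{b_k}\in[0,1].
\]
Equation \eqref{eq:res-R} and the Sherman--Morrison formula give
\begin{equation}\label{eq:rankone}
D_{R'}(t_k)-D_R(t_k)=c_kb_k^\top,\qquad b_k=(1+\nu_k)c_k .
\end{equation}
The derivative of $t\ip{a}{J_R(t)a}$ is $|J_R(t)a|^2$, which is nonincreasing and at most one. Thus $\tau_k$ is a lower Riemann sum for $\nu_k$, and
\begin{equation}\label{eq:riemann}
0\leqslant\nu_k-\tau_k\leqslant h .
\end{equation}

\begin{proposition}\label{prop:expand}
Let $2\leqslant p\leqslant N$ and $q=\lfloor K/p\rfloor$. Then
\begin{equation}\label{eq:expand}
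\begin{split}
W_q(R',\xi')-W_q(R,\xi)-\eps a={}&-b_q(\eps-m_q)+\frac13c_qM_q+\frac h3\sum_{k=1}^{q-1}f_kM_k\\
&+\sqrt h\sum_{k=1}^q(\alpha_kg_k+\alpha_k^*g_k^*)+E .
\end{split}
\end{equation}
The vectors $\alpha_k,\alpha_k^*$ are $\Y_{k-1}$-measurable. For every unit vector $\theta$ we have $\|\ip{\theta}{E}\|_p\leqslant Cp/N$ and
\begin{equation}\label{eq:alpha}
\max\{|\ip{\theta}{\alpha_k}|,|\ip{\theta}{\alpha_k^*}|\}\leqslant2w_k\big(t_k^{1/2}|\ip{\theta}{f_k}|+t_k^{-1/2}|\ip{\theta}{c_k}|\big).
\end{equation}
\end{proposition}

\begin{proof}
For $a=0$ all terms vanish, so let $a\neq0$. Sums run over $1\leqslant k\leqslant q$ unless indicated. We write $U\simeq U'$ if $\|\ip{\theta}{U-U'}\|_p\leqslant Cp/N$ for all unit vectors $\theta$. Recall that $h\leqslant N^{-3}$.

\textbf{1}. Let $\tilde\xi$ be the array before the fresh noise is mixed in. By Lemma~\ref{lem:mu},
\[
\tilde\xi_k=\xi_k+(\eta_k-x_k)e_k=\xi_k+\sqrt h\,(\eps-\mu_k)b_k .
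\]
Also $\sqrt h\ip{b_k}{\tilde\xi_k}=\beta_k\eta_k=\Delta u_k-\beta_k^2\mu_k$. Hence \eqref{eq:rankone} gives
\[
W_q(R',\tilde\xi)-W_q(R,\xi)=\sum c_k(\Delta u_k-\beta_k^2\mu_k)+\sum hD_R(t_k)b_k(\eps-\mu_k).
\]
By \eqref{eq:res-t}, $b_{k-1}-b_k=hD_R(t_k)b_{k-1}$. This vector differs from $hD_R(t_k)b_k$ by at most $h^2N^2$. Since $\|D_R(t)\|_{\op}\leqslant\sqrt{N/t}$, we also have $\sum|b_{k-1}-b_k|\leqslant2\sqrt N$. Replacing $hD_R(t_k)b_k$ by $b_{k-1}-b_k$, and then $\mu_k$ by $m_{k-1}$, therefore costs at most $C(hN^2+\sqrt{Nhp})$ in $L^p$. Thus
\[
W_q(R',\tilde\xi)-W_q(R,\xi)\simeq\sum c_k(\Delta u_k-\beta_k^2m_{k-1})+\sum(b_{k-1}-b_k)(\eps-m_{k-1}).
\]

\textbf{2}. Since $b_0=a$ and $m_0=0$, summation by parts turns the last sum into
\[
\eps a-b_q(\eps-m_q)-\sum(1+\nu_k)c_k\Delta m_k .
\]
By \eqref{eq:riemann} and $|\Delta m_k|\leqslant\sqrt h|y_k|$, replacing $\nu_k$ by $\tau_k$ here costs at most $C\sqrt{hp}$. Moreover $\Delta A_k=(1+\tau_k)\Delta m_k+\beta_k^2m_{k-1}-\Delta u_k$. It follows that
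\begin{equation}\label{eq:A}
W_q(R',\tilde\xi)-W_q(R,\xi)-\eps a\simeq-b_q(\eps-m_q)-\sum c_k\Delta A_k .
\end{equation}

\textbf{3}. Lemma~\ref{lem:cancel} gives
\[
-\sum c_k\Delta A_k=\frac13\sum c_k\Delta M_k-\sum c_k\psi_k\beta_k\eta_k-\sum c_k\delta_k .
\]
By \eqref{eq:M1}, the last sum has $L^p$ norm at most $C\sqrt{pq}\,hp\leqslant Cp\sqrt h$ in every direction, so it is negligible. By \eqref{eq:res-t}, $|c_k-c_{k+1}-hf_k|\leqslant h^2N^2$. By \eqref{eq:moments} and \eqref{eq:tq}, $\|M_k\|_p\leqslant C$ for $k\leqslant q$. Another summation by parts gives
\[
\sum c_k\Delta M_k\simeq c_qM_q+h\sum_{k=1}^{q-1}f_kM_k .
\]

\textbf{4}. It remains to treat the terms with $\psi_k$ and the difference between $\xi'$ and $\tilde\xi$. From \eqref{eq:rotate},
\[
\eta_k=\frac{\rho_kg_k+g_k^*}{s_k},\qquad \zeta_k-\eta_k=\frac{s_k}{1+\rho_k}(g_k-g_k^*).
\]
The first identity gives
\[
\psi_k\beta_k\eta_k=\sqrt h\,\chi_k(\rho_kg_k+g_k^*),\qquad \chi_k=\frac{\psi_k}{\sqrt{t_k}\,\bar w_k},\qquad|\chi_k|\leqslant\frac{2w_k}{\sqrt{t_k}} .
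\]
The second, together with $D_{R'}(t_k)e_k=(1+\nu_k)f_k/|b_k|$, gives
\[
W_q(R',\xi')-W_q(R',\tilde\xi)=\sqrt h\sum\lambda_kf_k(g_k-g_k^*),\qquad \lambda_k=\frac{(1+\nu_k)\sqrt{t_k}\,\bar w_k}{1+\rho_k}\leqslant2\sqrt{t_k}\,w_k .
\]
Adding this to \eqref{eq:A} proves the proposition with $\alpha_k=\lambda_kf_k-\rho_k\chi_kc_k$ and $\alpha_k^*=-\lambda_kf_k-\chi_kc_k$.
\end{proof}

The size of $s_k$ was chosen to balance the two terms in \eqref{eq:alpha}. Less noise would increase $\chi_k$, and more noise would increase $\lambda_k$.

\section{Summation of the expansion}\label{sec:sum}

Let $a_1,\ldots,a_N$ be as in Theorem~\ref{thm:signs}. Draw a uniformly random permutation of the indices and label the vectors and their signs in that order. Put $R_i=\sum_{j\leqslant i}a_ja_j^\top$, so that $R_0=0$ and $R_N=R$.

Let $\xi^0$ be a Gaussian array, let $\eps_i$ be signs, and let $g^i$ be standard normal vectors in $\R^K$, all independent. For $i=1,\ldots,N$, apply the step of Section~\ref{sec:step} with the matrix $R_{i-1}$, the vector $a_i$ and the inputs $(\xi^{i-1},\eps_i,g^i)$. Call the output $\xi^i$. A superscript $i$ marks the other quantities of the $i$-th step. By Proposition~\ref{prop:step} and induction, given the order, each $\xi^i$ is a Gaussian array independent of $(\eps_j,g^j)_{j>i}$.

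The first lemma shows that the terms of \eqref{eq:expand} add up like martingale differences.

\begin{lemma}\label{lem:twosided}
Fix the order, and let $p\geqslant2$. For every $k$ and every deterministic $\omega\in\R^N$,
\begin{equation}\label{eq:twosided}
\Big\|\sum_i\omega_i(\eps_i-m_k^i)\Big\|_p\leqslant2\sqrt p\,|\omega|,\qquad
\Big\|\sum_i\omega_iM_k^i\Big\|_p\leqslant Cp^{3/2}t_k|\omega| .
\end{equation}
If the real random variables $\kappa_k^i$ are $\Y_{k-1}^i$-measurable, then
\begin{equation}\label{eq:noise}
\max\Big\{\Big\|\sum_{i,k}\kappa_k^ig_k^i\Big\|_p^2,\ \Big\|\sum_{i,k}\kappa_k^ig_k^{*i}\Big\|_p^2\Big\}\leqslant p\sum_{i,k}\|\kappa_k^i\|_p^2 .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{1}. Fix $k$ and let
\[
\mathcal G_i=\sigma\big(\xi^i_{\leqslant k},\,g^{*i}_{\leqslant k},\,(\eps_j,g^j)_{j>i}\big),\qquad 0\leqslant i\leqslant N,
\]
where $g^{*0}$ is omitted. By causality in $k$, every variable of step $i$ with index at most $k$ is $\mathcal G_{i-1}$-measurable. In particular $\mathcal G_i\subset\mathcal G_{i-1}$. The later inputs $(\eps_j,g^j)_{j>i}$ are independent of step $i$, so Proposition~\ref{prop:step}(iii) gives
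\[
\E[\eps_i\mid\mathcal G_i]=m_k^i,\qquad \E[\varphi_k^i\mid\mathcal G_i]=M_k^i .
\]
Thus $\eps_i-m_k^i$ and $\varphi_k^i-M_k^i$ are martingale differences when $i$ runs from $N$ down to $1$. The first bound in \eqref{eq:twosided} follows from \eqref{eq:M1}.

\textbf{2}. The variable $\varphi_k^i$ is $\eps_i$ times a function of $\xi^{i-1}$. Hence the $\varphi_k^i$ are martingale differences when $i$ runs from $1$ up to $N$. Write $M_k^i=\varphi_k^i-(\varphi_k^i-M_k^i)$, and apply \eqref{eq:M1} and \eqref{eq:moments} to each part. This gives the second bound in \eqref{eq:twosided}.

\textbf{3}. For the first sum in \eqref{eq:noise}, list the pairs $(i,k)$ with $i$ increasing and, for fixed $i$, with $k$ increasing. Use the filtration $\sigma(\xi^0,(\eps_j)_{j\leqslant i},(g^j)_{j<i},g^i_{\leqslant k})$ and apply \eqref{eq:M2}.

For the second sum, list the pairs with $i$ decreasing and, for fixed $i$, with $k$ increasing. The sigma-fields
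\[
\mathcal H_{i,k}=\sigma\big(\xi^i,\,g^{*i}_{\leqslant k},\,(\eps_j,g^j)_{j>i}\big)
\]
increase along this list, since $\mathcal H_{i,K}\subset\mathcal H_{i-1,0}$. By Proposition~\ref{prop:step}(ii), $g_k^{*i}$ is standard normal and independent of $\mathcal H_{i,k-1}$. By Proposition~\ref{prop:step}(iii), $\kappa_k^i$ is $\mathcal H_{i,k-1}$-measurable. So \eqref{eq:M2} applies again.
\end{proof}

The second lemma bounds the coefficients. It is the only place where the random order is needed.

\begin{lemma}\label{lem:order}
Let $\theta$ be a unit vector and $1\leqslant k\leqslant K$. For every order,
\begin{equation}\label{eq:telescope}
\sum_i\ip{\theta}{c_k^i}^2\leqslant\frac1{t_k},\qquad\sum_i\ip{\theta}{b_k^i}^2\leqslant\frac4{t_k}.
\end{equation}
If $2\leqslant p\leqslant1/t_k$, the function $Q_k=\sum_i\ip{\theta}{f_k^i}^2$ of the random order satisfies $\|Q_k\|_p\leqslant8t_k^{-3}$.
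\end{lemma}

\begin{proof}
\textbf{1}. Write $t=t_k$. By \eqref{eq:res-R} and \eqref{eq:rankone},
\[
J_{R_{i-1}}(t)-J_{R_i}(t)=t(1+\nu_k^i)\,c_k^i(c_k^i)^\top .
\]
The sum over $i$ equals $I_d-J_R(t)\preccurlyeq I_d$. This proves \eqref{eq:telescope}, because $b_k^i=(1+\nu_k^i)c_k^i$ and $0\leqslant\nu_k^i\leqslant1$.

\textbf{2}. Reveal the order from the last position to the first. Let $\E_i$ denote expectation given the positions after $i$. Under this conditioning $R_i$ is known, and $a_i$ is uniform among the $i$ remaining vectors. Thus $\E_i[a_ia_i^\top]=R_i/i$. Put
\[
U_i=t^2\ip{\theta}{f_k^i}^2\in[0,1],\qquad V_i=\ip{\theta}{c_k^i}^2\in[0,1].
\]
The matrices $J=J_{R_i}(t)$, $D=D_{R_i}(t)$ and $R_i$ commute, and $0\preccurlyeq tD\preccurlyeq I_d$. Hence
\[
\E_iU_i=\frac1i\ip{\theta}{(tD)^2J^2R_i\theta}\leqslant\frac1i\ip{\theta}{J^2R_i\theta}=\E_iV_i .
\]
By convexity of the exponential,
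\[
\E_ie^{U_i/4-V_i}\leqslant\tfrac12\E_i\big[e^{U_i/2}+e^{-2V_i}\big]\leqslant1+\tfrac12(e^{1/2}-1)\E_iU_i-\tfrac12(1-e^{-2})\E_iV_i\leqslant1 .
\]
Iterating gives $\E\exp(\frac14\sum_iU_i-\sum_iV_i)\leqslant1$. Since $\sum_iV_i\leqslant1/t$, we get $\P(t^2Q_k>4/t+4x)\leqslant e^{-x}$ for $x\geqslant0$. Therefore $\|t^2Q_k\|_p\leqslant4/t+4p\leqslant8/t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signs}]
\textbf{1}. Take $\xi=\xi^N$. For every order, the signs are independent and $\xi$ is a Gaussian array. So the order is independent of the signs, and it is also independent of $\xi$.

Given the signs, draw the order, $\xi^0$ and the $g^i$, and run the $N$ steps. Given $\xi$, draw the order and reverse the steps for $i=N,\ldots,1$ by Proposition~\ref{prop:step}(iv). This samples the correct law, because the later steps depend on step $i$ only through $\xi^i$. Each procedure costs $O(NKd^3)$ operations. All formulas are measurable in $(a_i)$.

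\textbf{2}. Sum \eqref{eq:expand} over $i$. Since $W_q(0,\xi^0)=0$, the left side telescopes to $W_q(R,\xi)-\sum_i\eps_ia_i$. We first bound the right side in the direction $\theta$, in $L^p$ conditionally on the order.

The terms $E^i$ contribute at most $Cp$. By \eqref{eq:twosided}, \eqref{eq:telescope} and \eqref{eq:tq}, the terms with $b_q^i$ and $c_q^i$ contribute at most
\[
C\sqrt p\,t_q^{-1/2}+Cp^{3/2}t_q^{1/2}\leqslant Cp .
\]
Applying \eqref{eq:twosided} separately for each $k$, the terms $hf_k^iM_k^i/3$ contribute at most
\begin{equation}\label{eq:third}
Cp^{3/2}h\sum_{k=1}^qt_kQ_k^{1/2}.
\end{equation}
By \eqref{eq:noise}, \eqref{eq:alpha}, \eqref{eq:moments} and \eqref{eq:telescope}, the terms with $g_k^i$ and $g_k^{*i}$ contribute at most
\begin{equation}\label{eq:fourth}
C\sqrt p\Big(h\sum_{k=1}^q(pt_k)^2\big(t_kQ_k+t_k^{-2}\big)\Big)^{1/2}=Cp^{3/2}\Big(h\sum_{k=1}^q\big(t_k^3Q_k+1\big)\Big)^{1/2}.
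\end{equation}

\textbf{3}. Now take the $L^p$ norm over the order and use Lemma~\ref{lem:order} with the triangle inequality. The norm of \eqref{eq:third} is at most $Cp^{3/2}h\sum_{k\leqslant q}t_k^{-1/2}\leqslant Cp^{3/2}t_q^{1/2}$. The norm of \eqref{eq:fourth} is also at most $Cp^{3/2}t_q^{1/2}$. Since $t_q\leqslant1/p$, this proves \eqref{eq:signs}.
\end{proof}

\section{One coupling for general summands}

We will apply Theorem~\ref{thm:signs} to random vectors $a_i$. The next lemma replaces the resulting random covariance by its mean.

\begin{lemma}\label{lem:randomcov}
Let $a_1,\ldots,a_N$ be independent random vectors of norm at most one. Put $\hat R=\sum_ia_ia_i^\top$ and $\bar R=\E\hat R$, and let $\xi$ be an independent Gaussian array. If $p\geqslant2$, $t_q\leqslant1/p$ and $|\theta|=1$, then
\[
\big\|\ip{\theta}{W_q(\hat R,\xi)-W_q(\bar R,\xi)}\big\|_p\leqslant Cp .
\]
\end{lemma}

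\begin{proof}
Put $\theta_k=J_{\bar R}(t_k)\theta$ and $\Xi_i=(\sqrt h\ip{a_i}{\theta_k}a_i)_{k\leqslant q}\in(\R^d)^q$. Given $\hat R$, the variable to be bounded is centered normal. By \eqref{eq:res-R}, its variance is
\[
h\sum_{k\leqslant q}\big|J_{\hat R}(t_k)(\hat R-\bar R)\theta_k\big|^2\leqslant\Big|\sum_i(\Xi_i-\E\Xi_i)\Big|^2 .
\]
It suffices to bound $|\sum_i(\Xi_i-\E\Xi_i)|$ by $C\sqrt p$ in $L^p$.

Let $Y=\sum_i|\Xi_i|^2$. Its terms are independent and at most $t_q\leqslant1/p$. Since $\int_0^\infty\lambda(1+t\lambda)^{-2}dt\leqslant1$ for $\lambda\geqslant0$, we have $\E Y\leqslant h\sum_k\ip{\theta_k}{\bar R\theta_k}\leqslant1$. Thus $\E e^{pY}\leqslant e^{(e-1)p}$, so $\P(Y>2+x)\leqslant e^{-px}$ and $\|Y\|_p\leqslant3$. Symmetrization and the Khintchine--Kahane inequality \cite[Chapters~4 and~6]{lt} bound the required norm by $C\sqrt p\,\|Y^{1/2}\|_p\leqslant C\sqrt p$.
\end{proof}

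\begin{proof}[Proof of Theorem~\ref{thm:main}]
By scaling, assume $B=1$. Then $\|\Sigma\|_{\op}\leqslant n$. Under any coupling, \eqref{eq:M1} and \eqref{eq:M2} give $\|\ip{\theta}{S-G}\|_p\leqslant2\sqrt{pn}$, which is at most $2p$ when $p\geqslant n$. For $n=1$ we may therefore take $G$ independent of $X_1$. For $n\geqslant2$ it remains to construct the coupling and prove \eqref{eq:main} for $2\leqslant p\leqslant n$. Put $L=\lceil\log_2n\rceil$ and $K=n^6$.

\textbf{1}. \emph{The coupling.} Start with independent vectors $X^L_{i,j}$, $1\leqslant i\leqslant n$, $1\leqslant j\leqslant2^L$, where $X^L_{i,j}$ has the law of $X_i$. For $\ell=L,\ldots,1$ do the following. Form the $N_\ell=n2^{\ell-1}$ vectors
\[
a^\ell_{i,j}=\tfrac12\big(X^\ell_{i,2j-1}-X^\ell_{i,2j}\big),\qquad 1\leqslant j\leqslant2^{\ell-1}.
\]
They have norm at most one, and $n\leqslant N_\ell\leqslant n^2$, so $K\geqslant N_\ell^3$. Conditionally on everything drawn so far, draw $(\eps^\ell,\xi^\ell)$ from the coupling of Theorem~\ref{thm:signs} for these vectors. From now on the superscript of $\xi^\ell$ refers to the level $\ell$. Keep one member of each pair:
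\[
X^{\ell-1}_{i,j}=\tfrac12\big(X^\ell_{i,2j-1}+X^\ell_{i,2j}\big)+\eps^\ell_{i,j}a^\ell_{i,j}\in\big\{X^\ell_{i,2j-1},X^\ell_{i,2j}\big\}.
\]

Given the earlier draws, $\eps^\ell$ is uniform. Thus all the signs are independent of each other and of $X^L$. It follows that each $X^\ell$ is again a family of independent vectors with the prescribed laws, and we set $X_i=X^0_{i,1}$. In the same way, $\xi^L,\ldots,\xi^1$ are independent Gaussian arrays, independent of $X^L$, and $\xi^\ell$ is independent of $X^\ell$.

Let $\hat R_\ell=\sum_{i,j}a^\ell_{i,j}(a^\ell_{i,j})^\top$ and $\Sigma_\ell=\E\hat R_\ell=2^{\ell-2}\Sigma$. Then
\begin{equation}\label{eq:budget}
\sum_{\ell=1}^L4^{1-\ell}\Sigma_\ell=(1-2^{-L})\Sigma .
\end{equation}
Define
\[
G=\sum_{\ell=1}^L2^{1-\ell}W_K(\Sigma_\ell,\xi^\ell)+\Gamma ,
\]
where $\Gamma$ is an independent centered Gaussian vector chosen so that $\Cov(G)=\Sigma$. Its required covariance is positive semi-definite by Lemma~\ref{lem:cov} and \eqref{eq:budget}. So $G\sim N(0,\Sigma)$.

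\textbf{2}. \emph{The error.} Put $S_\ell=2^{-\ell}\sum_{i,j}X^\ell_{i,j}$ and $T_\ell=\sum_{i,j}\eps^\ell_{i,j}a^\ell_{i,j}$. Then $S_0=S$ and $S_{\ell-1}=S_\ell+2^{1-\ell}T_\ell$. With $q=\lfloor K/p\rfloor$, we get
\[
S-G=S_L+\sum_{\ell=1}^L2^{1-\ell}\big(T_\ell-W_q(\Sigma_\ell,\xi^\ell)\big)-H,\qquad H=G-\sum_{\ell=1}^L2^{1-\ell}W_q(\Sigma_\ell,\xi^\ell).
\]
By \eqref{eq:M1}, $\|\ip{\theta}{S_L}\|_p^2\leqslant pn2^{-L}\leqslant p$. Theorem~\ref{thm:signs}, applied conditionally on $X^\ell$, gives
\[
\|\ip{\theta}{T_\ell-W_q(\hat R_\ell,\xi^\ell)}\|_p\leqslant Cp .
\]
By Lemma~\ref{lem:randomcov}, the same bound holds with $\Sigma_\ell$ in place of $\hat R_\ell$. Finally, $H$ is centered Gaussian. Since $h\|\Sigma_\ell\|_{\op}^2\leqslant1$, Lemma~\ref{lem:cov}, \eqref{eq:tq} and \eqref{eq:budget} give
\[
\Cov(H)=2^{-L}\Sigma+\sum_{\ell=1}^L4^{1-\ell}\big(\Sigma_\ell-\Cov W_q(\Sigma_\ell,\xi^\ell)\big)\preccurlyeq CpI_d .
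\]
So $\|\ip{\theta}{H}\|_p\leqslant Cp$. Summing the geometric series proves (i).

\textbf{3}. \emph{From the summands to $G$.} For each $i$, the signs select one index $j_i\leqslant2^L$ with $X_i=X^L_{i,j_i}$. Given $(X_i)$, draw all the signs independently, put $X_i$ in position $(i,j_i)$, and fill the other positions with fresh draws. Because the signs are independent of $X^L$, this samples the conditional law of $X^L$ and the signs. These determine all the vectors $a^\ell_{i,j}$.

Given $X^L$ and the signs, the arrays $\xi^\ell$ are independent, and each has the conditional law supplied by Theorem~\ref{thm:signs}. Sample them, draw $\Gamma$ by a Cholesky factorization, and form $G$.

\textbf{4}. \emph{From $G$ to the summands.} Draw an independent copy $((\xi^\ell_\circ)_\ell,G_\circ)$ of the Gaussian family $((\xi^\ell)_\ell,G)$. Solve $\Sigma z=G-G_\circ$ and put
\[
\xi_k^\ell=\xi^\ell_{\circ,k}+2^{1-\ell}\sqrt h\,D_{\Sigma_\ell}(t_k)z .
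\]
By Gaussian regression, this samples the arrays conditionally on $G$. Draw $X^L$ independently. For $\ell=L,\ldots,1$, form the vectors $a^\ell_{i,j}$, sample $\eps^\ell$ given $\xi^\ell$ by Theorem~\ref{thm:signs}, and form $X^{\ell-1}$. Output $X^0$.

Each algorithm uses at most $n2^L\leqslant2n^2$ draws of the summands and $O(\sum_\ell N_\ell Kd^3)=O(n^8d^3)$ operations. This proves (ii) and (iii).
\end{proof}

\section{Rounding and Hungarian constructions in polynomial time}

In this section $m$ and $r$ denote integers. We call a coupling \emph{efficient} if both conditional laws can be sampled with a number of operations polynomial in the size of the input. The factorization below is the one that defines the norm $\gamma_2$ of discrepancy theory \cite{mnt}.

\begin{corollary}\label{cor:factor}
Let $Y_1,\ldots,Y_n$ be independent centered vectors in $\R^d$ with $|Y_i|\leqslant B$ and known covariances. Let an $m\times n$ matrix be given as $\mathsf A=\mathsf U\mathsf V$, where the rows of $\mathsf U$ have norm at most $\gamma$ and the columns of $\mathsf V$ have norm at most one. There is an efficient coupling of $(Y_i)$ with independent vectors $G_i\sim N(0,\Cov Y_i)$ such that, for every unit vector $\theta$ and $x\geqslant0$,
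\[
\P\Big(\max_{j\leqslant m}\Big|\sum_i\mathsf A_{j,i}\ip{\theta}{Y_i-G_i}\Big|>CB\gamma(\log(2m)+x)\Big)\leqslant e^{-x}.
\]
\end{corollary}

\begin{proof}
Let $\mathsf v_i$ be the $i$-th column of $\mathsf V$ followed by the $i$-th coordinate vector of $\R^n$. Apply Theorem~\ref{thm:main} to $X_i=\mathsf v_i\otimes Y_i$, which has norm at most $\sqrt2B$. The Gaussian vector has the law of $\sum_i\mathsf v_i\otimes G_i$, and we read off the $G_i$ from its last $n$ blocks. The $j$-th sum in the statement is the inner product of $S-G$ with $(\mathsf U_{j,\cdot},0)\otimes\theta$, a vector of norm at most $\gamma$. Use \eqref{eq:tail} and a union bound.
\end{proof}

Take first $d=1$, $\mathsf U=I_m$, and signs $Y_i$. For any matrix $\mathsf A$ with columns of norm at most one, we can then round $g\sim N(0,I_n)$ in polynomial time to a vector $\eps$ that is exactly uniform on $\{-1,1\}^n$, with
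\[
\P\big(\max_j|(\mathsf A\eps-\mathsf Ag)_j|>C(\log(2m)+x)\big)\leqslant e^{-x}.
\]
The Gram--Schmidt walk \cite{bdgl} rounds a point of the cube with constant sub-Gaussian error in every direction, but its signs are in general dependent. Here the error is sub-exponential and the signs are independent.

Next let $\Lambda=\lceil\log_2n\rceil+1$. Every $i\leqslant n$ lies in $\Lambda$ dyadic subintervals of $\{1,\ldots,2^{\Lambda-1}\}$, and every initial segment is a disjoint union of at most $\Lambda$ of them. So the matrix $\mathsf A_{j,i}=1_{\{i\leqslant j\}}$ has a factorization with $\gamma=\Lambda$. This gives an efficient coupling of random walks with
\[
\P\Big(\max_{j\leqslant n}\Big|\sum_{i\leqslant j}\ip{\theta}{Y_i-G_i}\Big|>CB\log(2n)(\log(2n)+x)\Big)\leqslant e^{-x}.
\]
The bound exceeds the one-dimensional bound of \cite{kmt} by one logarithm, and it does not depend on $d$ or on the covariances.

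\begin{corollary}\label{cor:empirical}
Let $F$ be the distribution function of a given law on $\{1,\ldots,m\}^r$, and let $F_n$ be the empirical distribution function of $n$ independent observations. Let $\mathbb B$ be the centered Gaussian process on this grid with covariance $F(z\wedge z')-F(z)F(z')$. Put $\Lambda=\lceil\log_2m\rceil+1$. There is a coupling of the sample with $\mathbb B$ such that, for all $x\geqslant0$,
\[
\P\Big(\max_z\big|\sqrt n(F_n(z)-F(z))-\mathbb B(z)\big|>\frac{C\Lambda^r(r\Lambda+x)}{\sqrt n}\Big)\leqslant e^{-x}.
\]
Both conditional laws can be sampled in time polynomial in $n$ and $(4m)^r$.
\end{corollary}

\begin{proof}
Let $\mathsf v(y)$ be the indicator vector of the dyadic boxes that contain $y$. It has at most $(4m)^r$ coordinates and squared norm $\Lambda^r$. Each set $\{y\leqslant z\}$ is a disjoint union of at most $\Lambda^r$ dyadic boxes. Hence $1_{\{y\leqslant z\}}=\ip{\theta_z}{\mathsf v(y)}$ with $|\theta_z|^2\leqslant\Lambda^r$.

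For the observations $Y_i$, apply Theorem~\ref{thm:main} to $X_i=\mathsf v(Y_i)-\E\mathsf v(Y_i)$ with $B=2\Lambda^{r/2}$, and put $\mathbb B(z)=n^{-1/2}\ip{\theta_z}{G}$. This process has the stated covariance. It determines $G$ by inclusion and exclusion, and $X_i$ determines $Y_i$. The bound follows from \eqref{eq:tail} and a union bound over the $m^r$ grid points.
\end{proof}

For fixed $r$ and $m=n\geqslant2$, the algorithms run in time polynomial in $n$ and the error has order $n^{-1/2}(\log n)^{r+1}$. The classical constructions reach $n^{-1/2}$ up to logarithms for $r=1$ \cite{kmt} and for the uniform law with $r=2$ \cite{tus}. For $r\geqslant3$, the rates of \cite{massart,rio-l} lose a power of $n$.

\section{Sharpness and earlier bounds}

\subsection{Sharpness for every moment}

No coupling, efficient or not, improves the order of \eqref{eq:main} over the class of bounded summands. Let $d=1$ and let the $X_i$ be signs. Since $S$ is an integer, every coupling satisfies
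\[
\|S-G\|_2\geqslant\|\operatorname{dist}(G,\mathbb Z)\|_2\geqslant c\qquad\text{for all }n .
\]
This settles bounded $p$. For large $p$, choose $c_0>0$ such that $\|G\|_p\geqslant c_0\sqrt{pn}$ for all $p\geqslant2$, and take $n=\lfloor c_0^2p/4\rfloor$. Since $|S|\leqslant n$,
\[
\|S-G\|_p\geqslant c_0\sqrt{pn}-n\geqslant n\geqslant cp .
\]
Placing independent copies of the first example in $d$ orthogonal directions shows that $\E|S-G|^2\geqslant cd$ may hold for every coupling. So the Euclidean error of our algorithms is also optimal.

\subsection{Earlier bounds for bounded summands}

For $|X_i|\leqslant B$, the guarantees compare as follows. The first line is the Gaussian case of \cite[Section~2]{cmu} and holds in probability.
\[
\begin{array}{rll}
\text{Yurinskii coupling \cite{cmu}:}&\max_j|S_j-G_j|\lesssim B(n\log 2d)^{1/3},&\text{existence;}\\[2pt]
\text{aggregate bound \cite{fang}:}&\E|S-G|^2\lesssim B^2d,&\text{existence;}\\[2pt]
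\text{coordinate-wise bound \cite{ruan}:}&\|\ip{\theta}{S-G}\|_2\lesssim B\text{ on an eigenbasis},&\text{existence;}\\[2pt]
\text{Theorem~\ref{thm:main}:}&\|\ip{\theta}{S-G}\|_p\lesssim Bp\text{ for all }\theta,p,&\text{polynomial time.}
\end{array}
\]
By \eqref{eq:tail}, the last line gives $\max_j|S_j-G_j|\lesssim B\log(2d)$ in probability, whatever the number of summands.

\end{document}
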